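\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\sH}{\mathsf H}
\newcommand{\sC}{\mathsf C}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Horseshoes on generic energy levels]{Horseshoes on generic energy levels without the contact type condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that transverse homoclinic orbits, and hence positive topological entropy, are $C^\infty$-generic on two classes of energy levels, for any number $n\ge2$ of degrees of freedom. The first class consists of all compact regular energy levels in $\R^{2n}$. The second consists of the levels $e_0(L)<c<c_u(L)$ of a Tonelli Lagrangian on an arbitrary closed manifold, perturbed by potentials only. In both cases, generically, every hyperbolic closed orbit whose index has absolute value at least three has a transverse homoclinic orbit. The proof combines Struwe's monotonicity argument with an equivariant minimax.
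\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $n\ge 2$. Let $L:TM\to\R$ be a \emph{Tonelli Lagrangian}, that is, a smooth function which is superlinear and has positive definite Hessian on each fiber. Its flow preserves the energy $E_L=L_v\cdot v-L$. We write $A_L$ for the action and put
\begin{align*}
e_0(L)&=\max_{x\in M}E_L(x,0),\\
c_u(L)&=\inf\{k: A_{L+k}\ge0\text{ on all contractible closed curves}\}.
\end{align*}

A \emph{transverse homoclinic orbit} of a hyperbolic closed orbit $\gamma$ is an orbit other than $\gamma$ along which $W^s(\gamma)$ and $W^u(\gamma)$ meet transversely in the energy level. It persists under perturbations and produces a horseshoe. The question whether typical Hamiltonian systems have such orbits goes back to Poincar\'e. We study it in two settings.
\begin{itemize}
\item[(L)] The level is $E_L^{-1}(c)$ with $e_0(L)<c<c_u(L)$. The perturbations are Ma\~n\'e's: $L-u$, with $u\in C^\infty(M)$.
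\item[(H)] The level is a compact connected component of a regular level $H^{-1}(c)$ of an arbitrary smooth function on $\R^{2n}$. The perturbations are $H+u$, with $u$ smooth.
\end{itemize}
The words small, dense and generic always refer to the $C^\infty$ topology.

Contreras, Miranda and Perona \cite{CMP} proved that, when $M$ is a surface, a $C^2$-small potential creates positive entropy on any prescribed level above $e_0(L)$. In higher dimension they need a non-hyperbolic closed orbit, or infinitely many closed orbits. Their work extends the $C^2$ results on geodesic flows in \cite{CP,C10}; see \cite{Mi} for magnetic flows on surfaces. The $C^\infty$ results of \cite{KW,CMz,CDHR} concern three-dimensional Reeb flows and rely on surfaces of section. For symplectic maps in any dimension, homoclinic points are $C^1$-generic \cite{T72,Xi}, and Ginzburg and G\"urel \cite{GG} remarked that this might also hold in $C^\infty$.

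The levels in (L) and (H) need not be of contact type \cite{CMaP}, and in (H) they may have no closed orbit at all \cite{Gi}. Closed orbits are known to exist for almost every energy \cite{St,C06}. When one of them is not hyperbolic, the question has a known local answer.

\begin{prop}\label{local}
In either setting, if the level has a non-hyperbolic closed orbit, then an arbitrarily small perturbation has a transverse homoclinic orbit.
\end{prop}

For (L) this is \cite[Proposition 1]{CMP}. The statement there records the entropy, and its proof in \cite[\S4]{CMP} gives the homoclinic orbit. That proof applies \cite[Theorem 4.1]{C10} after the perturbation theorems of \cite{RR,CaM}; see also \cite{AsB}. For (H) the perturbation theorems are those of \cite{Ro,T70}.

The remaining case is that all closed orbits are hyperbolic. It is there that \cite{CMP,C10} use Franks' lemma, which confines them to the $C^2$ topology. We treat this case by a variational argument.

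A closed hypersurface of $\R^{2n}$ determines its Hamiltonian flow up to a time change, so our first result can be stated without a Hamiltonian.

\begin{thm}\label{mainH}
Let $n\ge2$. Among all closed connected smooth hypersurfaces of $\R^{2n}$, those which carry a transverse homoclinic orbit form an open and dense set.
\end{thm}

This is false in general symplectic manifolds. Herman \cite{He} found open sets of hypersurfaces in symplectic tori on which the flow is quasi-periodic.

\begin{thm}\label{mainL}
Let $L$ be a Tonelli Lagrangian on a closed connected manifold of dimension $n\ge2$, and let $c\in\R$. In the open set
\[
\mathcal U=\{u\in C^\infty(M): e_0(L-u)<c<c_u(L-u)\},
\]
the potentials for which $E_{L-u}^{-1}(c)$ carries a transverse homoclinic orbit form an open and dense set.
\end{thm}

We can also prescribe the closed orbit. A prime hyperbolic closed orbit $\gamma$ has an integer \emph{index} $i(\gamma)$. In (L) it is the Morse index for the free period action. In (H) it is the mean Conley--Zehnder index of the linearized flow in $\R^{2n}$.

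\begin{thm}\label{every}
For a residual set of hypersurfaces in $\R^{2n}$, and for a residual set of potentials in $\mathcal U$, every prime hyperbolic closed orbit with $|i(\gamma)|\ge3$ has a transverse homoclinic orbit.
\end{thm}

Adding a small constant to $L$ covers the endpoint $c=c_u(L)$, so we obtain:

\begin{cor}
Take a compact regular level in $\R^{2n}$, or a level $e_0(L)<c\le c_u(L)$ of a Tonelli Lagrangian. An arbitrarily small perturbation, by a potential in the second case, gives it positive topological entropy and exponential growth of the number of closed orbits.
\end{cor}

We make no claim about Tonelli levels outside this range, or about homoclinic orbits of a prescribed $\gamma$ with $|i(\gamma)|\le2$.

The proof has two steps. In Section~\ref{homoclinic} we penalize, with a small weight $t$, the time spent away from $\gamma$. The iterate $\gamma^k$ is cancelled in homology within an action window whose width is independent of $k$ and $t$. Hence the cancelling minimax value has bounded derivative at some $t$. This derivative controls the time that the corresponding closed orbit spends away from $\gamma$, and a homoclinic connection appears as $k\to\infty$. The index condition prevents the iterates of $\gamma$ from cancelling each other. In Section~\ref{three} we show that, if all closed orbits are hyperbolic, one of them satisfies this condition.

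Several ideas are borrowed. The monotonicity argument is Struwe's \cite{St}; Contreras \cite{C06} applied it to subcritical levels. Bounded action windows were used to deduce infinitely many closed orbits from a hyperbolic one in \cite{GG,CGGM}. Our bounds on the windows come from displacement \cite[Chapter 5]{HZ} in (H), and from Bangert's device of moving one loop at a time \cite{Ba} in (L). Section~\ref{three} is inspired by Hingston's use of equivariant homology modulo a prime \cite{Hi}. Since the Palais--Smale condition may fail, we express that idea through a single minimax class.

\section{Minimax for monotone families}\label{minimax}

Let $\M$ be a Hilbert manifold with a continuous action of $S^1=\R/\Z$ by isometries. The functions $S:\M\to\R$ in this section are invariant and have locally Lipschitz gradient. We write $S^a=\{S<a\}$, and $\sH_*$ for singular homology.

\subsection{Nondegenerate circles}

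Consider a critical $S^1$-orbit with stabilizer $\Z_k$ and value $\ell$. We call it a \emph{nondegenerate circle of index $\lambda$} if it has a neighborhood $S^1\times_{\Z_k}O$ with the following properties. The slice $O$ is a ball in a sum $V\oplus W$ of orthogonal representations, with $\dim V=\lambda$. On $O$ the function $S$ is twice Gateaux differentiable, and its Hessian is uniformly negative definite on $V$ and uniformly positive definite on $W$.

Integrating the Hessian along a ray gives $dS(v+w)[w-v]>0$ off the origin. So $S$ decreases along the flow $(e^\theta v,e^{-\theta}w)$. A \emph{block} is a neighborhood
\[
U=S^1\times_{\Z_k}\{\|v\|<r,\ \|w\|<r'\},
\]
with $r'$ so small that $S<\ell$ where $\|v\|\ge r/2$. The flow retracts both $U\cap S^\ell$ and $U\setminus\{v=0\}$ onto $U\cap\{\|v\|\ge r/2\}$. Hence $(U,U\cap S^\ell)$ has the same homology, equivariant or not, as the \emph{local pair}
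\[
S^1\times_{\Z_k}(V,V\setminus0).
\]
The singular homology of the local pair lies in degrees $\lambda$ and $\lambda+1$.

\subsection{A homology theory}

Let $\Gamma=\Z_3\subset S^1$. For a pair $X$ of $S^1$-spaces, let $\sC(X)$ be its singular chain complex over $\mathbb F_3$. Let $\varsigma$ be the fundamental cycle of $S^1$ formed by the three arcs $[j/3,(j+1)/3]$. Let $Bx$ be the image of the shuffle product $\varsigma\times x$ under the action.

Then $\partial B=-B\partial$, and $B^2=0$ by graded commutativity. The three arcs act in the same way on the fixed pair $X^\Gamma$, so $B=0$ on $\sC(X^\Gamma)$.

Give $\sC(X)[z]$, with $\deg z=2$, the differential
\[
xz^j\mapsto(\partial x)z^j+(Bx)z^{j-1},\qquad z^{-1}=0.
\]
Fix integers $d>d_0$ of the same parity and put $j_0=(d-d_0)/2$. The complex $\sC(X^\Gamma)[z]$ is the direct sum of the subcomplexes
\[
F=\bigoplus_{j\ge j_0}\sC(X^\Gamma)z^j,\qquad F'=\bigoplus_{j<j_0}\sC(X^\Gamma)z^j.
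\]
Define
\[
\E_*(X)=\sH_*\big(\sC(X)[z]/F\big).
\]
This theory has exact sequences of triples and compact supports. Filtering by powers of $z$ shows that an equivariant map which is a homology isomorphism on $X$ and on $X^\Gamma$ is an isomorphism on $\E_*$. Thus $\E_*$ satisfies excision and equivariant homotopy invariance.

\begin{lem}\label{Elocal}
Let $X=S^1\times_{\Z_k}(V,V\setminus0)$ and $\lambda=\dim V$.
\begin{itemize}
\item[(a)] If $3\nmid k$, then $\E_q(X)=0$ for $q\ne\lambda$.
\item[(b)] If $3\mid k$ and $\lambda_0=\dim V^\Gamma$ satisfies $\lambda-d=3(\lambda_0-d_0)$, then $\E_d(X)=0$.
\end{itemize}
\end{lem}

\begin{proof}
If $\Z_k$ reverses the orientation of $V$, then $\sH_*(X)=0$. Otherwise $\sH_*(X)$ is $\mathbb F_3$ in degrees $\lambda$ and $\lambda+1$, and $B$ acts between them as multiplication by $\pm k$. For $3\nmid k$ this is an isomorphism and $X^\Gamma$ is empty, which proves (a).

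Let $3\mid k$ and put $P=\sC(X)[z]/\sC(X^\Gamma)[z]$. Triangulate the unit ball of $V$ equivariantly. The cells outside $V^\Gamma$ have stabilizers of order prime to $3$. Applying (a) to them gives $\sH_q(P)=0$ for $q>\lambda$. The homology of $F$ lies in degrees $\ge\lambda_0+2j_0$, and that of $F'$ in degrees $\le\lambda_0+2j_0-1$. We use the exact sequences
\[
\sH_d(F)\to\sH_d(\sC(X)[z])\to\E_d(X)\to\sH_{d-1}(F),
\]
\[
\sH_d(F')\to\E_d(X)\to\sH_d(P).
\]

If $\lambda>d$, then $\lambda_0>d_0$, and both neighbors of $\E_d(X)$ in the first sequence vanish. If $\lambda<d$, then $\lambda_0<d_0$, and both neighbors in the second sequence vanish.

Suppose $\lambda=d$, so that $\lambda_0=d_0$. Then $\sH_{d-1}(F)=0$. The first arrow of the first sequence is injective, because $\sH_{d+1}(P)=0$. Its source is $\sH_{\lambda_0}(X^\Gamma)$ and its target is $\sH_\lambda(X)$. These have the same dimension, since $\Gamma$ defines a complex structure on $V/V^\Gamma$ that $\Z_k$ preserves. So the arrow is onto and $\E_d(X)=0$.
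\end{proof}

\subsection{The monotonicity lemma}

Let $I$ be a compact interval. A family $S_t$, $t\in[t_0,t_1]$, is \emph{admissible on $I$} if $G_t=\partial_tS_t\ge0$ and the following conditions hold.
\begin{itemize}
\item[(A1)] $S_{t+\delta}\ge S_t+\delta G_t-\mathrm{const}\cdot\delta^2$ for $\delta>0$, and $\|dG_t\|$ is bounded on each sublevel set of $G_t$.
\item[(A2)] In each set $\{S_t\in I,\ G_t\le R\}$ the Palais--Smale condition holds, and unit speed negative gradient lines can be continued as long as they stay in the set and away from critical points.
\end{itemize}

\begin{lem}\label{struwe}
Let $a<a'<b<b'$ and $R>(b-a')/(t_1-t_0)$, and let $S_t$ be admissible on $[a,b']$. Let $\mathcal H$ be $\sH$ or $\E$. Suppose that, for every $t$, each critical point of $S_t$ with value in $[a,b']$ and with $G_t\le R+3$ lies on a nondegenerate circle whose local pair has $\mathcal H_q=0$. Then the map
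\[
\mathcal H_q(S_{t_1}^b,S_{t_1}^a)\longrightarrow\mathcal H_q(S_{t_0}^{b'},S_{t_0}^{a'})
\]
is zero.
\end{lem}

\begin{proof}
Suppose that a class $\alpha$ has nonzero image. Let $\alpha_t$ be its image in $\mathcal H_q(S_t^{b'},S_t^a)$. Let $m(t)$ be the infimum of the $r>a$ for which $\alpha_t$ comes from $(S_t^r,S_t^a)$. The function $m$ is nondecreasing, with values in $[a',b]$. So $m'(t)<R$ at some $t<t_1$. Fix this $t$ and write $S,G,m$ for $S_t,G_t,m(t)$.

For small $\delta>0$, the class $\alpha_t$ is represented in $Y_\delta=S_{t+\delta}^{m+R\delta}$. By (A1), every point of $Y_\delta$ satisfies $S<m-\delta$ or $G<R+2$.

By (A2), the critical points with $S=m$ and $G\le R+3$ form finitely many circles. Let $U\subset S^{b'}$ be a union of disjoint blocks around them. Let $U'$ be an invariant neighborhood of the circles at positive distance from $\M\setminus U$. There are $\eps,\kappa>0$ such that $\|dS\|\ge\kappa$ on
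\[
\{|S-m|\le\eps,\ G\le R+3\}\setminus U'.
\]
Follow the unit speed negative gradient flow for time $\sqrt\delta$, with an invariant cut-off which equals $1$ on the part of this set where $|S-m|\le\eps/2$ and $G\le R+\frac52$.

Take a point of $Y_\delta$ with $S\ge m-\delta$. If $\delta$ is small, then $G\le R+\frac52$ along its trajectory. If the trajectory meets $U'$, it ends in $U$. Otherwise it ends in $S^m$, because $\kappa\sqrt\delta>R\delta$. Thus $\alpha_t$ comes from $(S^m\cup U,S^a)$.

By excision, $\mathcal H_q(S^m\cup U,S^m)=0$. So $\alpha_t$ comes from $(S^m,S^a)$. By compactness of supports it comes from $(S^r,S^a)$ for some $r<m$, a contradiction.
\end{proof}

We say that $S$ has \emph{depth at most $C$} on an interval if, for all $a<b$ in it, the inclusion
\[
(S^b,S^a)\longrightarrow(S^{b+C},S^{a+C})
\]
is zero in singular homology with any coefficients.

\section{The action of a Tonelli Lagrangian}\label{tonelli}

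In setting (L), choose a smooth contractible closed curve $\omega$ and $\eps_0>0$ with $A_{L+c+\eps_0}(\omega)<0$. We modify $L$ outside a compact set containing the velocities of $\omega$ and the levels near $c$, so that it becomes quadratic at infinity. Put
\[
\M=H^1(S^1,M)\times(0,\infty),\qquad S(x,T)=T\int_0^1\big(L(x,\dot x/T)+c\big).
\]

We use the following standard facts \cite{AS,C06}, \cite[\S2]{AB}. The function $S$ has locally Lipschitz gradient and is twice Gateaux differentiable. Its critical points are the closed orbits of energy $c$, and $T$ is their period. We have $\partial_TS=c-\int_0^1E_L(x,\dot x/T)$. A sequence with $\|dS\|\to0$ has a convergent subsequence if $T$ stays in a compact subset of $(0,\infty)$.

Let $g:TM\to\R$ be the sum of a positive potential and a nonnegative function with compact support. We consider families
\begin{equation}\label{famL}
S_t=S+tG,\qquad G(x,T)=T\int_0^1g(x,\dot x/T),
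\end{equation}
for which $L+tg$ is Tonelli and $0\le tg\le\eps_0$. We also put
\[
\varrho(x,T)=T+\frac1T\int_0^1|\dot x|^2 .
\]

\begin{lem}\label{depthL}
The family \eqref{famL} is admissible on every compact interval not containing $0$. There is $C>0$, independent of $g$ and $t$, such that $S_t$ has depth at most $C$ on $\R$.
\end{lem}

\begin{proof}
A bound on $G$ bounds $T$, and hence $\|dG\|$. This gives (A1). We have $|S_t|\le\mathrm{const}\cdot\varrho$. So if $|S_t|$ is bounded away from $0$ and $T$ is small, the mean energy is large and $\partial_TS_t\le-1$. Therefore neither Palais--Smale sequences nor negative gradient lines approach $T=0$. This gives (A2).

Let $q_0$ be the base point of $\omega$. Choose a homotopy of loops based at $q_0$, with uniformly bounded speed, from the trivial loop of period $0$ to $\omega$. For $r\ge0$, let $\omega^r$ consist of $\lfloor r\rfloor$ copies of $\omega$ followed by the stage $r-\lfloor r\rfloor$ of this homotopy.

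Take a finite partition of unity $\chi_1,\dots,\chi_J$ on $M$. We choose it so that, near the support of $\chi_j$, there is a smooth family of paths $\eta_{j,q}:[0,1]\to M$ from $q$ to $q_0$. Define a loop $\omega_j(q,r)$ based at $q$ as follows. For $r\le1$ it follows $\eta_{j,q}|_{[0,r]}$ and returns. For $r\ge1$ it follows $\eta_{j,q}$, then $\omega^{r-1}$, and returns along $\eta_{j,q}$.

The $(L+c+\eps_0)$-action of $\omega_j(q,r)$ is less than $C_1-\eps_1r$, for some constants $C_1,\eps_1>0$. Hence the concatenation
\[
\Omega(q,r)=\omega_1(q,\chi_1(q)r)*\dots*\omega_J(q,\chi_J(q)r)
\]
has action less than $C-\eps_1r$, where $C=JC_1$.

Let $\Psi_r(x,T)$ be obtained by inserting $\Omega(x(0),r)$ at the base point of the loop. The inserted loops have bounded speed, so $\Psi_r$ is a continuous homotopy of $\M$, starting at the identity. It satisfies $S_t\circ\Psi_r<S_t+C-\eps_1r$. For large $r$ it carries $S_t^b$ into $S_t^{a+C}$, through maps of pairs $(S_t^b,S_t^a)\to(S_t^{b+C},S_t^{a+C})$.
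\end{proof}

Since $c>e_0(L)$, the orbits of energy $c$ are, up to parametrization, the extremals of the homogeneous Lagrangian
\[
\mathcal F(x,v)=\min_{a>0}a\,\big(L(x,v/a)+c\big).
\]
Along a closed orbit $\gamma$, the second variation of $\int\mathcal F$ is a Sturm--Liouville operator $J$ on the normal bundle, with positive leading coefficient. The monodromy of $J\xi=0$ is the linearized Poincar\'e map.

\begin{lem}\label{indexL}
Let $\gamma$ be a prime hyperbolic closed orbit. Then $\gamma^k$ lies on a nondegenerate circle of $S$ with stabilizer $\Z_k$ and index $k\,i(\gamma)$. If $3\mid k$, then $\dim V^\Gamma=k\,i(\gamma)/3$.
\end{lem}

\begin{proof}
The Hessian $Q_0$ of $S$ is the second variation of $\int\mathcal F$ plus $\int(\delta E)^2/L_{vv}(\dot\gamma,\dot\gamma)$, where $\delta E$ is the variation of the energy. Modulo time shifts, the normal component and $\delta E$ are free coordinates on the space of variations. So $Q_0$ is nondegenerate on a slice, and has the index of $J$. By Bott's formula \cite{Bo}, this index is $k\,i(\gamma)$, because no multiplier has modulus one. The $\Gamma$-fixed variations are those of $\gamma^{k/3}$, which gives the last statement.

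In an exponential chart of the slice, let $V$ be an invariant maximal negative subspace consisting of smooth variations. Let $W$ be its $Q_0$-orthogonal complement. It remains to check that the Hessian $Q_y$ stays definite on $V$ and $W$ for $y$ near $0$; compare \cite[\S4]{AS}. On the finite-dimensional space $V$ this follows from dominated convergence.

Suppose $y_j\to0$, and let $w_j\in W$ be unit vectors with $\limsup Q_{y_j}(w_j)\le0$. We may assume that $w_j\to w$ weakly. The leading term of $Q_{y_j}(w_j)$, which is quadratic in $\dot w_j$, is uniformly positive definite and lower semicontinuous along the sequence. All the other terms converge. So $Q_0(w)\le0$, and $w=0$. Then the other terms tend to zero while the leading term stays bounded away from zero, a contradiction.
\end{proof}

\section{The reduced action in $\R^{2n}$}\label{euclid}

In setting (H) we may change $H$ away from the level, multiply it by a nonzero constant, and translate. So we assume the following: $c=0$; the set $\{|H|\le1\}$ is a compact collar of the level without critical points; $\{H\le1\}$ lies in a ball $\mathbb B$; and $H(0)<-1$.

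Identify $\R^{2n}$ with $\mathbb C^n$. For a Hamiltonian $K(\theta,x)$ which equals a constant outside a compact set, the action of a loop $x:S^1\to\mathbb C^n$ is
\[
\Phi_K(x)=A(x)-\int_0^1K(\theta,x)\,d\theta,\qquad A(x)=\frac12\int_0^1\langle-\sqrt{-1}\,\dot x,x\rangle .
\]

We recall the saddle point reduction \cite{AZ}, \cite[Chapters 4 and 6]{Lo}. Let $N$ be a multiple of $3$ with $|\nabla^2K|<2\pi N$, and let $\M$ be the space of trigonometric polynomials of degree at most $N$. For $\xi\in\M$, the function $\Phi_K(\xi+\cdot)$ is strictly convex in the Fourier modes above $N$ and strictly concave in the modes below $-N$.Let $x(\xi)$ be its saddle point, and put $S_K(\xi)=\Phi_K(x(\xi))$. The loop $x(\xi)$ depends in a Lipschitz way, in the uniform norm, on $\xi$ and on parameters. The function $S_K$ is $C^2$, and its critical points correspond to the $1$-periodic orbits of $K$. It is invariant when $K$ is autonomous. Being a minimax, it is nonincreasing in $K$ and satisfies
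\[
|S_K-S_{K'}|\le\|K-K'\|_\infty .
\]
We always take one $N$ large enough for all the Hamiltonians in use, and put
\[
\nu=2nN+n,\qquad \nu_0=2nN/3+n .
\]

Fix a smooth $\chi:\R\to[0,1]$ which equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. We require $\chi'>0$ on $(0,1)$, and $|\chi''|\ge\chi'$ near $0$ and $1$. A \emph{profile} of height $\Theta\ge3$ and width $\rho$ is a translate, by at most $\rho$, of $h(e)=\Theta\chi(e/\rho)$.

Given $\Theta$ and $0<T_0<T_1$, take $\rho$ small. Then each point with $T_0\le h'\le T_1$ is of one of two kinds:
\begin{itemize}
\item \emph{inner}: $h\le1$ and $h''\ge T_0/\rho$;
\item \emph{outer}: $h\ge\Theta-1$ and $h''\le-T_0/\rho$.
\end{itemize}
We take $T_0$ to be a lower bound for the periods of closed orbits in the collar, valid for all Hamiltonians near $H$.

For a smooth $0\le g\le1$ and small $t\ge0$ we consider the family
\begin{equation}\label{famH}
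S_t=S_{K_t},\qquad K_t=h(H-tg).
\end{equation}
Its constant critical loops have value $0$ or $-\Theta$. Any other critical loop is a closed orbit of $H-tg$ on some level $e$, with period $T=h'(e)$. Its value is $A-h(e)$, where $|A|\le\mathrm{const}\cdot T$. At such a loop, $G_t$ is the integral of $g$ along the orbit over the time $T$.

\begin{lem}\label{depthH}
The family \eqref{famH} is admissible on every compact interval not containing $-\Theta$. There is $C>0$, depending only on $\mathbb B$, such that $S_t$ has depth at most $C$ on $(-\Theta,\infty)$ and on $(-\infty,-\Theta-C)$.
\end{lem}

\begin{proof}
The derivative $G_t(\xi)=\int_0^1h'(H-tg)\,g$, evaluated along $x(\xi)$, is nonnegative and Lipschitz in $(t,\xi)$. This gives (A1).

Let $K$ be any Hamiltonian equal to $\Theta$ outside a compact set. The difference $\nabla S_K-\nabla A$ is bounded, so the nonconstant part of a Palais--Smale sequence is bounded. If the constant part tends to infinity, then eventually $S_K=A-\Theta$ near the sequence, and the values tend to $-\Theta$. This gives (A2).

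Let $P$ be a compactly supported Hamiltonian whose time-one map $\psi$ displaces $\mathbb B$. Choose $C/2$ larger than $\|P\|_\infty$ and than the absolute values of the actions of the $1$-periodic orbits of $P$. Let $\varphi^\theta$ be the flow of $K=K_t$, and put $K'(\theta,x)=K(x)+P(\varphi^{-\theta}x)$.

The time-one map of $K'$ is $\varphi^1\circ\psi$. Its fixed points are those of $\psi$, and they lie outside $\mathbb B$. Since actions add under composition \cite[Chapter 5]{HZ}, the critical values of $S'=S_{K'}$ lie within $C/2$ of $-\Theta$. Also $|S'-S_t|<C/2$. Hence the inclusion $(S_t^b,S_t^a)\to(S_t^{b+C},S_t^{a+C})$ factors through $(S'^{\,b+C/2},S'^{\,a+C/2})$. In the stated ranges this pair has no homology.
\end{proof}

\begin{lem}\label{indexH}
Let a critical loop of $S_t$ be the $k$-th iterate of a prime hyperbolic orbit $\gamma$ on the level $e$. Let $\tau(\cdot)$ be the period of the continuation of $\gamma$, as a function of the energy. Suppose $|h''(e)|>|k\tau'(e)|$. Then the loop lies on a nondegenerate circle with stabilizer $\Z_k$, whose index is
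\[
\nu+k\,i(\gamma)\ \text{ if }h''(e)>0,\qquad \nu+k\,i(\gamma)-1\ \text{ if }h''(e)<0 .
\]
In the first case, if $3\mid k$, then $\dim V^\Gamma=\nu_0+k\,i(\gamma)/3$.
\end{lem}

\begin{proof}
The linearized time-one map is the symplectic sum of a hyperbolic matrix and a shear. The shear acts on the tangent plane of the cylinder of closed orbits, and its coefficient is $h''(e)-k\tau'(e)\ne0$. So the nullity is one.

The Morse index is $\nu$ plus the Maslov-type index of the linearized flow \cite[\S6.1]{Lo}. The difference between the latter and the mean index $k\,i(\gamma)$ depends only on the conjugacy class of the endpoint. It is additive, and it vanishes for hyperbolic matrices \cite[\S8.3]{Lo}. So it depends only on the sign of the shear.

We compute it for $n=1$, $K=h(|x|^2/2)$ and a simple circle, where the mean index is $2$. The modes from $-N$ to $0$ contribute $2N+2=\nu+1$ negative directions. The radial direction is negative exactly when $h''>0$. This proves the two formulas.

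On $\M^\Gamma$, a rescaling of time identifies $S_K/3$ with the reduction of $\Phi_{K/3}$ at order $N/3$. This gives the last statement.
\end{proof}

\section{Levels with only hyperbolic closed orbits}\label{three}

\begin{prop}\label{indexthree}
In either setting, let $s>0$ be small. Suppose that all closed orbits with energy in $[c,c+2s]$ are hyperbolic. Then one of these levels carries a prime closed orbit whose index is a positive multiple of $3$.
\end{prop}

\begin{proof}
In (L) we may assume that $M$ is orientable. Indeed, a prime orbit of the orientation cover projects to $\gamma$ or $\gamma^2$ for a prime orbit $\gamma$, and Lemma~\ref{indexL} applies. In (L) we put $\nu=\nu_0=0$.

We use the theory $\E$ with
\[
d=\nu+3(n-1),\qquad d_0=\nu_0+n-1 .
\]
Put $b=(n-1)C+1$ and $R=b/s$. Take the family \eqref{famL} or \eqref{famH} with $g=1$ and $t\in[0,s]$. At a nonconstant critical loop, $G_t$ is the period.

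In (H) we choose the untranslated profile as follows. First take $\Theta>b$ so large that outer orbits of period at most $R+3$ have negative value. The closed orbits of period at most $R+3$ in our range of energies form a compact family. So we can then take $\rho<s$ so small that Lemma~\ref{indexH} applies to all of them.

In both settings, a critical point with positive value and $G_t\le R+3$ is now an iterate $\gamma^k$ on a nondegenerate circle of index $\nu+k\,i(\gamma)$. If $3\mid k$, then $\dim V^\Gamma=\nu_0+k\,i(\gamma)/3$. By Lemma~\ref{Elocal}, its local pair has $\E_d=0$ unless
\begin{equation}\label{want}
3\nmid k\quad\text{and}\quad k\,i(\gamma)=3(n-1).
\end{equation}
It is enough to show that \eqref{want} occurs.

\emph{Claim.} There are $\eps\in(0,1)$ and a homology class $\mu$ of degree $d-1$ of the complex
\[
\bigoplus_{j\le n-2}\sC\big(S_s^{\eps/2},S_s^{1-b}\big)z^j
\]
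whose image in $\E_{d-1}(S_0^\eps,S_0^0)$ is nonzero.

Assume the claim. Each application of the depth bound raises both levels by $C$ and lowers by one the highest power of $z$ needed to represent $\mu$. After $n-1$ applications, $\mu$ vanishes for the pair $(S_s^b,S_s^0)$. So its image in $\E_{d-1}(S_s^{\eps/2},S_s^0)$ is the boundary of a class $\alpha\in\E_d(S_s^b,S_s^{\eps/2})$. By naturality of the boundary, $\alpha$ has nonzero image in $\E_d(S_0^{b+1},S_0^\eps)$. Lemma~\ref{struwe} now forces \eqref{want}.

\emph{Proof of the claim in} (L). Since $c>e_0(L)$, there is $\kappa>0$ with
\[
L(x,v)+c-L_v(x,0)\cdot v\ge\kappa(1+|v|^2).
\]
The length of a loop is at most $\varrho/2$. The integral of the one-form $L_v(x,0)$ over a short loop is bounded by a constant times the square of its length. So $S_0\ge\kappa\varrho/2$ on $\{\varrho\le r\}$ for a small $r$.

Put $\eps=\kappa r/2$. The set $Y=S_0^\eps\cap\{\varrho<r\}$ is open and closed in $S_0^\eps$, and is disjoint from $S_0^0$. Embed $M$ in a Euclidean space. Sending a loop to the point of $M$ nearest to its mean value defines an invariant map $Y\to M$.

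Let $\mu=[M]z^{n-2}$, where $[M]$ is carried by the constant loops of a very small period. Its degree is $3n-4=d-1$. Its image in $\E_{d-1}(M)$ is nonzero, because $n-2<j_0=n-1$.

\emph{Proof of the claim in} (H). Split $\M=V_*\oplus W_*$ into the modes $\le0$ and the modes $>0$. Then $\dim V_*=\nu+n$ and $\dim V_*^\Gamma=\nu_0+n$.

Since $K_s\ge0$, we have $S_s\le A\le0$ on $V_*$. If the nonconstant part of $\xi$ is bounded and its constant part is large, then $S_s(\xi)=A(\xi)-\Theta$. Hence $S_s<1-b$ on $V_*$ outside a compact ball.

The homology of $V_*$ relative to the complement of this ball lies in the single degree $\nu+n$. So its generator times $z^{n-2}$ extends, by lower powers of $z$, to a cycle of degree $d-1$. This defines $\mu$.

Near the origin $S_0=A$. Take a small neighborhood $U=\{\|v\|<r,\ \|w\|<r\}$, and take $\eps$ smaller than the minimum of $A$ on the sphere of radius $r/2$ in $W_*$. Then $U\cap W_*\cap S_0^\eps$ is closed in $S_0^\eps$ and disjoint from $S_0^0$. Excision gives a map
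\[
\E_{d-1}(S_0^\eps,S_0^0)\longrightarrow\E_{d-1}(V_*,V_*\setminus0).
\]
For the pair $(V_*,V_*\setminus0)$, the homology of $F$ starts in degree $\nu_0+n+2j_0=d+1$. So passing to the quotient by $F$ is injective in degree $d-1$, and the image of $\mu$ is nonzero.
\end{proof}

\section{Flows with a hyperbolic closed orbit}\label{homoclinic}

\begin{prop}\label{connect}
In either setting, let $\gamma$ be a prime hyperbolic closed orbit with $|i(\gamma)|\ge3$. Then there is an arbitrarily small perturbation for which the continuation of $\gamma$ has a transverse homoclinic orbit.
\end{prop}

We first prove two lemmas.

\subsection{Cancellation in a bounded window}

\begin{lem}\label{window}
Let $S_t$, $t\in[0,2s]$, be admissible on $I=[\ell-C-3,\ell+C+2]$, and let $S_s$ have depth at most $C$ on $I$. Suppose that $S_0$ has a nondegenerate circle of value $\ell$ and index $\lambda$, with stabilizer of odd order $k$. Suppose that there are a block $U$ around it, a closed ball $\Delta\subset V$ centered at $0$ in this block, and $\eta\in(0,\frac12)$ such that
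\begin{equation}\label{disc}
\begin{gathered}
S_{2s}<\ell+\eta\ \text{ on }\Delta,\qquad S_{2s}<\ell-3\eta\ \text{ on }\partial\Delta,\\
S_0>\ell+2\eta\ \text{ on }U\cap\{v=0,\ \|w\|\ge r'/2\}.
\end{gathered}
\end{equation}
Put $R=(C+3)/s$. Then some $S_t$ has a critical point with value in $I$ and $G_t\le R+3$ which either is not on a nondegenerate circle, or is on one of index $\lambda\pm1$ or $\lambda\pm2$.
\end{lem}

\begin{proof}
Suppose not. We use rational coefficients, and $B$ again denotes the sweep by the circle. All the relevant local pairs have zero homology in degrees $\lambda-1$ and $\lambda+2$. By Lemma~\ref{struwe}, the two maps
\begin{align*}
\sH_{\lambda-1}(S_{2s}^{\ell-3\eta},S_{2s}^{\ell-C-3})&\longrightarrow\sH_{\lambda-1}(S_s^{\ell-2\eta},S_s^{\ell-C-2}),\\
\sH_{\lambda+2}(S_s^{\ell+C+1},S_s^{\ell+\eta})&\longrightarrow\sH_{\lambda+2}(S_0^{\ell+C+2},S_0^{\ell+2\eta})
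\end{align*}
are zero.

Apply the first map to $\partial\Delta$. We get a chain $y$ in $S_s^{\ell-2\eta}$ such that $\zeta=\Delta-y$ is a cycle of $(S_s^{\ell+\eta},S_s^{\ell-C-2})$. Then $B\zeta$ is a cycle of the same pair. By the depth bound,
\[
B\zeta=\partial y'+y_1,
\]
with $y'$ in $S_s^{\ell+C+1}$ and $y_1$ in $S_s^{\ell-2}$. The chain $y'$ is a cycle of $(S_s^{\ell+C+1},S_s^{\ell+\eta})$. Applying the second map to it gives $\partial y'=\partial y''$, with $y''$ in $S_0^{\ell+2\eta}$. Therefore $B\Delta$ vanishes in $\sH_{\lambda+1}(S_0^{\ell+2\eta},S_0^\ell)$.

By \eqref{disc}, the set $U\cap\{v=0\}\cap S_0^{\ell+2\eta}$ is closed in $S_0^{\ell+2\eta}$. It is disjoint from $S_0^\ell$. So excision maps the last group to $\sH_{\lambda+1}$ of the local pair. Since $k$ is odd, $\Z_k$ preserves the orientation of $V$, and the image of $B\Delta$ is $\pm k$ times a generator. This is a contradiction.
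\end{proof}

\subsection{The reversed orbit}

In (L), a potential cannot distinguish the two directions along a curve. Let $Z\subset M$ be the projection of $\gamma$. Let $\check\gamma$ be the circle of vectors of energy $c$ which are negative multiples of the velocities of $\gamma$. The next lemma is in the spirit of Bernard's study of symmetric orbits \cite{Be}.

\begin{lem}\label{reverse}
Every orbit of energy $c$ which projects into $Z$ is $\gamma$ or $\check\gamma$. After adding an arbitrarily small potential, either $\check\gamma$ is not an orbit, or it is a hyperbolic orbit different from $\gamma$.
\end{lem}

\begin{proof}
The set $Z$ is a finite union of embedded arcs. So an orbit projecting into $Z$ follows a single arc near each time in a dense set. Each ray of $TM$ contains exactly one vector of energy $c$. Hence the orbit lies in $\gamma\cup\check\gamma$. If it is not $\gamma$, it lies in the circle $\check\gamma$, and so it equals $\check\gamma$.

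We have $\check\gamma\ne\gamma$. Otherwise reversal would be an orientation-reversing involution of a circle without fixed points.

Suppose that the reversal of the continuation of $\gamma$ is an orbit for every small potential. Then $\gamma$ and $\check\gamma$ are disjoint. So the two tangents at a double point of the projection are not parallel, and there are finitely many double points.

Let $J$ and $\check J$ be the Jacobi operators of $\mathcal F(x,v)$ and $\mathcal F(x,-v)$ along the curve, parametrized by arclength. Let $a$ and $\check a$ be the inverse speeds of the two orbits. Take a conormal field $\psi$ supported away from the double points, and a potential $u$ with $u=0$ and $du=\psi$ along the curve.

For $L-\eps u$, the first variation of $\mathcal F$ is $-au$. So the normal displacement $\xi$ of the continuation satisfies $J\xi=a\psi$. Since the reversed curve remains an extremal, also $\check J\xi=\check a\psi$. These fields $\psi$ are dense in $L^2$, and $J:H^2\to L^2$ is invertible. It follows that $\check J=(\check a/a)J$. The two Jacobi equations have the same solutions, so $\check\gamma$ is hyperbolic.
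\end{proof}

\subsection{Proof of Proposition~\ref{connect}}

Let $\tau$ be the period of $\gamma$ and $i=i(\gamma)$. Let $A_0$ be $A_{L+c}(\gamma)$ in (L) and $A(\gamma)$ in (H). The derivative of $A_0$ with respect to the energy is $\tau$. So, after adding a small constant, we may assume $A_0\ne0$. In (L) we then apply Lemma~\ref{reverse}.

Choose a smooth function $0\le f\le1$ as follows. In (L) it is a potential which vanishes to infinite order on $Z$ and is positive elsewhere. In (H) it vanishes to infinite order on $\gamma$ and is positive elsewhere.

Fix an arbitrarily small $s>0$. For $t\in[0,2s]$ consider the system $L+tf$, or $H-tf$. It has $\gamma$ as a hyperbolic orbit, with the same linearization. We denote by $\gamma_{t,e}$ its continuation to nearby energies $e$. The largest invariant subset of the level $c$ inside $\{f=0\}$ is $\gamma$, or possibly $\gamma\cup\check\gamma$ in (L). In the second case $\check\gamma$ is also hyperbolic.

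Put $R=(C+3)/s$. This number does not depend on the large odd integer $k$ which we now introduce.

\emph{Step 1: long orbits in} (L). If $\check\gamma$ is an orbit, take $0\le\phi\le1$ with compact support in $TM$, equal to $0$ near $\gamma$ and to $1$ near $\check\gamma$. Otherwise put $\phi=0$. Use the family \eqref{famL} with
\[
g=f+k^{-1/2}\phi+\beta,\qquad 0<\beta<1/k.
\]

The iterate $\gamma^k$ is on a nondegenerate circle of $S_0$, with value $\ell=kA_0$ and index $\lambda=ki$. On a small ball $\Delta\subset V$, the term $\phi$ contributes nothing to $G$, and $f$ contributes $O(\|v\|^3)$. So \eqref{disc} holds if we choose first $\Delta$, then $\eta$, and then $\beta$ small enough. For large $k$ the interval $I$ does not contain $0$, and Lemma~\ref{window} applies.

By Lemma~\ref{indexL}, the iterates of the continuation of $\gamma$ lie on nondegenerate circles whose indices are multiples of $i$. None of $\lambda\pm1$, $\lambda\pm2$ is such a multiple. So we obtain $t_k\in[0,2s]$ and a closed orbit $\gamma_k$ of $L+t_k(f+k^{-1/2}\phi)$, with energy $e_k=c+t_k\beta$, which is not an iterate of $\gamma_{t_k,e_k}$. It satisfies
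\[
\int_{\gamma_k}f\le R+3,\qquad\int_{\gamma_k}\phi\le(R+3)\sqrt k .
\]
Its action is $kA_0+O(1)$. Hence its period $T_k$, which need not be minimal, is at least a positive constant times $k$.

\emph{Step 2: long orbits in} (H). Use the family \eqref{famH} with $g=f$ and the fixed height $\Theta=|A_0|+C+7$. Put $T_1=4k\tau$, and take the width $\rho<1/k$ small in terms of $k$. Translate the profile so that $0$ is an inner point with $h'(0)=k\tau$.

Then $\gamma^k$ is on a nondegenerate circle of $S_0$, with value $\ell=kA_0-h(0)$ and index $\lambda=\nu+ki$. Since $f$ is flat along $\gamma$, we have $S_{2s}-S_0=O(\|v\|^3)$ on $V$. So \eqref{disc} holds for suitable $\Delta$ and $\eta$. For large $k$ the interval $I$ is far from $0$ and from $-\Theta$, and Lemma~\ref{window} applies.

Suppose that the $j$-th iterate of $\gamma_{t,e}$ is a critical loop with value in $I$. Its action $A$ is $kA_0+O(1)$, so $j\le3k$ and its period is at most $T_1$. For small $\rho$, Lemma~\ref{indexH} applies to it, and $|A-jA_0|\le1$.

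If the loop is inner, its index differs from $\lambda$ by a multiple of $i$. If it is outer, then
\[
|(j-k)A_0|\ge\Theta-C-6>|A_0| .
\]
So $|j-k|\ge2$, and its index differs from $\lambda$ by at least $5$.

Thus Lemma~\ref{window} gives $t_k\in[0,2s]$ and a closed orbit $\gamma_k$ of $H-t_kf$, with energy $e_k\to0$, which is not an iterate of $\gamma_{t_k,e_k}$. Again $\int_{\gamma_k}f\le R+3$, and $T_k$ is at least a positive constant times $k$.

\emph{Step 3: the limit.} Pass to a subsequence with $t_k\to t$. The flows containing $\gamma_k$ converge smoothly to the flow of $L+tf$, or of $H-tf$, and $e_k\to c$.

Choose a small compact neighborhood $\mathcal N$ of $\gamma$. If $\check\gamma$ is an orbit, choose also a disjoint one $\check{\mathcal N}$ of $\check\gamma$, on which $\phi=1$; otherwise let $\check{\mathcal N}$ be empty. By hyperbolicity, a half-orbit of energy $c$ of the limit flow which stays in one of these neighborhoods is asymptotic to the closed orbit in it. Also, for large $k$, the only orbit of energy $e_k$ of the $k$-th flow contained in $\mathcal N$ is $\gamma_{t_k,e_k}$.

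By compactness there are $T_*,\eps_*>0$ with the following property. If an orbit of energy $c$ of the limit flow starts outside the interior of $\mathcal N\cup\check{\mathcal N}$, then $\int_{-T_*}^{T_*}f>\eps_*$ along it. The same holds for the $k$-th flow at energy $e_k$, when $k$ is large. Since $\int_{\gamma_k}f\le R+3$, the times at which $\gamma_k$ is outside $\mathcal N\cup\check{\mathcal N}$ are covered by a bounded number of intervals of bounded length.

The orbit $\gamma_k$ is not contained in $\mathcal N$. It spends a time $O(\sqrt k)=o(T_k)$ in $\check{\mathcal N}$. So at least one such interval is needed, and the time spent in $\mathcal N$ tends to infinity.

Pass to a further subsequence, and merge the intervals which stay at bounded distance. The remaining gaps have lengths tending to infinity. During each gap $\gamma_k$ stays in one of the two neighborhoods, and for at least one gap this is $\mathcal N$.

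Around each merged interval, $\gamma_k$ converges to an orbit of the limit flow. This orbit is neither $\gamma$ nor $\check\gamma$, and it is asymptotic in the past and in the future to the closed orbits determined by the adjacent gaps. We therefore get either an orbit homoclinic to $\gamma$, or two connecting orbits, from $\gamma$ to $\check\gamma$ and from $\check\gamma$ to $\gamma$.

\emph{Step 4: transversality.} We construct a function $w\ge0$ which vanishes near $\{f=0\}$ and on the connecting orbits. We require its Hessian to be positive definite, transversely to the curve, along a short arc of each connecting orbit.

In (H), take a cut-off times the squared distance to a short arc. In (L), do the same in $M$. This is possible for the following reason. By Lemma~\ref{reverse}, the projection of a connecting orbit leaves $Z$. Near a point outside $Z$, the projections of the connecting orbits form finitely many embedded arcs. Shrinking our arc, we can arrange that each of the others either contains it or misses it.

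Add $\eps w$ to the Hamiltonian. The closed orbits and the connecting orbits are unchanged. Along a connecting orbit, consider the tangent spaces of the unstable and stable manifolds at a late time, modulo the flow direction. The first is a path of Lagrangian subspaces depending on $\eps$, and the second is a fixed Lagrangian subspace.

The crossing form at $\eps=0$ is $\pm\int\operatorname{Hess}w(\xi,\xi)$, where $\xi$ is a solution of the linearized equation lying in both subspaces. If this integral vanishes, then $\xi$ is a multiple of the flow direction on the chosen arc, and hence everywhere. In (L) this uses the convexity of $L$ and the fact that $\xi$ is tangent to the energy level. So the crossing form is definite, and the two subspaces are transverse for small $\eps\ne0$ \cite{RS}.

If there are two connecting orbits, the inclination lemma gives a transverse homoclinic orbit of $\gamma$. Since $s$ and $\eps$ are arbitrarily small, the proposition follows. \qed

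\section{Proofs of the theorems}

\subsection{Proof of Theorems~\ref{mainH} and~\ref{mainL}}

Openness follows from the persistence of transverse homoclinic orbits. For density, note that replacing the level $c$ by a nearby level amounts to adding a small constant.

If there are non-hyperbolic closed orbits on levels arbitrarily close to $c$, apply Proposition~\ref{local}. Otherwise Proposition~\ref{indexthree} gives, on levels arbitrarily close to $c$, a prime hyperbolic closed orbit of index at least $3$. Apply Proposition~\ref{connect} to it. \qed

\subsection{Proof of Theorem~\ref{every}}

Call a prime closed orbit \emph{$j$-hyperbolic} if its length in phase space is at most $j$ and each multiplier $\zeta$ of its Poincar\'e map satisfies $|\log|\zeta||\ge1/j$. By compactness, a given level has finitely many such orbits. Moreover, every $j$-hyperbolic orbit of a sufficiently close system is the continuation of one of them, and has the same index.

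Let $\mathcal O_j$ be the set of systems in which every $j$-hyperbolic orbit with $|i|\ge3$ has a transverse homoclinic orbit. It is open by the preceding remark. It is dense, because we can apply Proposition~\ref{connect} to the finitely many orbits in turn, each time preserving the homoclinic orbits already obtained. The intersection of the sets $\mathcal O_j$ is the required residual set. \qed

\end{document}
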